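\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmno}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\gr}{gr}

\title[Abelian varieties in Brill--Noether loci]{Abelian varieties in Brill--Noether loci, continuous ranks and curves on abelian surfaces}
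\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Brill--Noether loci, continuous rank, Castelnuovo inequality, Frobenius morphism, abelian surfaces}
\subjclass[2020]{14H51, 14K12, 14H60}

\begin{document}

\begin{abstract}
Let $C$ be a curve of genus $g\geq 2$ which maps birationally onto its image in an abelian variety. We prove that a semistable bundle of rank $n$ and slope $\mu\geq 0$ on $C$ has continuous rank at most $n\mu^2/(4g-4)$. The proof applies Kneser's addition theorem to a filtration of the Frobenius neighbourhood of the curve. We show that the line bundles of degree $0<d<2g-2$ which attain the bound come from abelian surfaces containing $C$. As a consequence, an abelian variety contained in $W^r_d(C)$ comes from a covering as soon as $g-1>d^2/(4r+4)$. This bound is sharp for every $r$, and we classify the curves which reach it.
\end{abstract}

\maketitle
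\tableofcontents

\section*{Introduction}

Let $C$ be a smooth connected complex projective curve of genus $g\geq 2$. The \textit{Brill--Noether locus} $W^r_d(C)\subset \Pic^d(C)$ consists of the line bundles of degree $d$ with at least $r+1$ independent sections. We refer to \cite{ACGH} for the general theory of these loci. Assume that
\begin{equation}\label{eq:translate}
L+A\subset W^r_d(C),
\end{equation}
where $A\subset \Pic^0(C)$ is an abelian subvariety of positive dimension. The simplest examples are obtained by pulling back line bundles from another curve. We say that $A$ \textit{comes from a covering} if $A\subset \pi^*\Pic^0(Y)$ for some morphism $\pi:C\to Y$ of degree at least two onto a smooth curve.

\medskip

Abramovich and Harris \cite{AH91} raised the problem of deciding to what extent coverings account for the inclusions \eqref{eq:translate}. By Faltings' theorem, the case $r=0$ governs the existence of infinitely many points of degree $d$ on a curve over a number field. Debarre and Fahlaoui \cite{DF93} bounded the dimension of $A$ and constructed unexpected examples. The expectation which remains is that a covering must be present when the genus is large in terms of $d$ and $r$, and the problem is to say how large.

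The proof of the genus bound stated in \cite[Th.~2]{AH91} is incomplete (see \cite{DF93} and \cite[Section 1.1]{KV}). Kadets and Vogt \cite{KV} proved a bound of order $3d^2/4$ for curves whose infinitely many points of minimal degree $d$ are not explained by a covering. Debarre \cite{D94} obtained related bounds for the genus of a curve in a polarized abelian variety.

\medskip

In this paper we find, for every $r$, the sharp bound beyond which $A$ comes from a covering. The dual of the inclusion $A\subset\Pic^0(C)$ defines a morphism $a$ from $C$ to the dual abelian variety $B$ of $A$. Denote by $Y$ the normalization of $a(C)$, by $g_Y$ its genus, and by $e$ the degree of $C\to Y$. If $e\geq 2$, then $A$ comes from a covering. We prove the following result (see Theorem \ref{thm:BN}).

\begin{thmno}\label{thmA}
If \eqref{eq:translate} holds, then
\[
e\,(g_Y-1)\leq \frac{d^2}{4(r+1)}.
\]
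If in addition $d<2g-2$ and $g-1\geq d^2/(4r+4)$, then one of the following holds:
\begin{enumerate}[label=(\alph*)]
\item $A$ comes from a covering.
\item $g-1=d^2/(4r+4)$, the map $a$ embeds $C$ in the abelian surface $B$, and $L$ is the restriction of an ample line bundle $M$ which is numerically proportional to $C$ and satisfies $M^2=2r+2$.
\end{enumerate}
\end{thmno}

Case (b) occurs, with $A$ not coming from a covering, for every $r\geq 0$ and every $d=2k(r+1)$ with $k\geq 2$ (see Example \ref{ex:sharp}).

\medskip

We study \eqref{eq:translate} by means of the \textit{continuous rank} $h^0_a(\cE)$ of a bundle $\cE$, which is the number of sections of a general twist of $\cE$ by $\Pic^0(B)$. This invariant was introduced by Barja \cite{B15}, building on the covering trick of Pardini \cite{P05}. Barja, Pardini and Stoppino \cite{BPS20} developed continuous versions of the inequalities of Clifford and Castelnuovo. For a line bundle of degree $0\leq d\leq 2g-2$, Clifford's theorem on \'etale covers gives $h^0_a(L)\leq d/2$. If $a$ is birational onto its image, Castelnuovo's bound on these covers gives an estimate of order $d^2/(2g-2)$. We gain a factor of two, and we treat bundles of any rank (see Theorem \ref{thm:bound}).

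\begin{thmno}\label{thmB}
Let $a:C\to B$ be a morphism to an abelian variety which is birational onto its image. If $\cE$ is a semistable bundle on $C$ of rank $n$ and slope $\mu\geq 0$, then
\[
h^0_a(\cE)\leq \frac{n\,\mu^2}{4(g-1)}.
\]
\end{thmno}

No assumption is made on the singularities of $a(C)$. As in the classical theory of Castelnuovo, the extremal curves lie on surfaces (see Theorem \ref{thm:equality}).

\begin{thmno}\label{thmC}
Let $a:C\to B$ be birational onto its image, and assume that $a^*$ is injective on $\Pic^0(B)$. For a line bundle $L$ of degree $0<d<2g-2$ the following conditions are equivalent:
\begin{enumerate}[label=(\alph*)]
\item $h^0_a(L)=d^2/(4g-4)$.
\item $B$ is a surface, $a$ is an embedding, and $L\cong a^*M$ for a line bundle $M$ numerically equivalent to $\frac{d}{2g-2}\,a(C)$.
\end{enumerate}
\end{thmno}

We now describe the proofs. After reduction modulo a large prime $p$, we consider the bundle of algebras $\cT=a^*F_*\cO_B$, where $F$ is the Frobenius morphism. It is a limit of sums of line bundles of $\Pic^0(B)$, hence $\cE\otimes\cT$ has many sections. In Section \ref{sec:frob} we compare $\cT$ with a family of line bundles indexed by the monomials in the normal directions of the curve. The opposites of their degrees define a monotone subadditive function, whose mean value is determined by the genus. We show in Section \ref{sec:box}, by Kneser's theorem, that these three properties control the distribution of its values. This gives Theorem \ref{thmB}, together with the fact that equality forces $\dim B=2$ (see Section \ref{sec:bound}).

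On an abelian surface, the Fourier--Mukai transform provides a sheaf on $B$ which carries all the continuous sections of $L$. For extremal $L$, a Brunn--Minkowski inequality shows that this sheaf has rank one (see Sections \ref{sec:BM} and \ref{sec:equality}). The singular points of $a(C)$ are then excluded by a computation with the adjoint ideal. Theorem \ref{thmA} is deduced in Section \ref{sec:BN}.

\medskip

Notice that Theorem \ref{thmA} gives no restriction when $Y$ is elliptic, which is the case of the curves of Debarre and Fahlaoui. We do not classify the extremal bundles of rank greater than one.

\section{Basic notions about continuous ranks}\label{sec:basic}

In this section we fix the notation and state the results on continuous ranks which are used later. For details we refer to \cite{B15,BPS20,JP20}. We work over the complex numbers, except in Section \ref{sec:frob}. We set
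\[
\boxed{\kappa}:=2g-2.
\]

\begin{definition}
Let $a:C\to B$ be a morphism to an abelian variety of dimension $b$. The \textit{continuous rank} of a bundle $\cE$ on $C$ is
\[
\boxed{h^0_a(\cE)}:=\min\{h^0(C,\cE\otimes a^*\alpha)\mid \alpha\in\Pic^0(B)\}.
\]
The map $a$ is \textit{strongly generating} if $a^*:\Pic^0(B)\to\Pic^0(C)$ is injective. We say that $a$ is \textit{birational} if it is birational onto its image.
\end{definition}

The minimum is attained on a dense open subset of $\Pic^0(B)$. Hence $h^0_a$ is subadditive in exact sequences.

\begin{remark}\label{rem:strong}
Up to a translation, $a$ factors through a strongly generating map $a'$ from $C$ to the dual of $a^*\Pic^0(B)$. One has $h^0_{a'}=h^0_a$, and $a'$ is birational if $a$ is. If $a$ is strongly generating, then no nonzero invariant $1$-form vanishes on $C$, that is, the tangent lines of $a(C)$ span $\Lie B$. If $a$ is birational, then $b\geq 2$, since $g\geq 2$.
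\end{remark}

Assume that $a$ is strongly generating, and fix an ample line bundle $H$ on $B$. Denote by $k_B$ the multiplication by an integer $k\geq1$. If $\cF$ is a coherent sheaf on $B$ and $y=j/k^2$ with $j\in\Z$, one sets
\[
h^i_\cF(y):=k^{-2b}\,h^i(B,k_B^*\cF\otimes H^{j}\otimes\alpha),\quad\text{for general }\alpha\in\Pic^0(B).
\]
This number depends only on $y$. The alternating sum of the $h^i_\cF(y)$ is the Hilbert polynomial $\chi(\cF\otimes H^{y})$.

We denote by $\boxed{a_k:C_k\to B}$ the base change of $a$ by $k_B$. The curve $C_k$ is a connected \'etale cover of $C$ of degree $k^{2b}$, and $a_k$ is birational if $a$ is. If $L$ is a line bundle on $C$, with pull-back $L_k$ to $C_k$, we write $\boxed{\psi_L}:=h^0_{a_*L}$. Thus
\begin{equation}\label{eq:psi}
\psi_L(j/k^2)=k^{-2b}\,h^0_{a_k}(L_k\otimes a_k^*H^j).
\end{equation}

\begin{theorem}[{\cite{BPS20}}]\label{thm:BPS}
The function $\psi_L$ extends to a continuous convex function on $\R$.
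\end{theorem}

The function $\psi_L$ vanishes for $y\ll0$, so it is nondecreasing.

We denote by $\Phi$ the Fourier--Mukai functor from $B$ to $\widehat B=\Pic^0(B)$ defined by the Poincar\'e bundle, and by $\varphi_H:B\to\widehat B$ the isogeny defined by $H$. By \cite{M81}, $\Phi$ is an equivalence of derived categories. Its inverse is $(-1_B)^*\widehat\Phi[b]$, where $\widehat\Phi$ is the functor in the opposite direction. We use the following result of Jiang and Pareschi.

\begin{theorem}[{\cite[Section 2]{JP20}}]\label{thm:JP}
Let $\cF$ be a coherent sheaf on $B$. For every sufficiently small rational number $t>0$ one has
\[
h^i_\cF(-t)=\frac{t^b}{\chi(H)}\;\chi\big(\varphi_H^*R^i\Phi(\cF)\otimes H^{1/t}\big).
\]
\end{theorem}

\section{Subadditive functions on a box}\label{sec:box}

In this section we prove the combinatorial estimate behind Theorem \ref{thmB}. Let $p$ be a prime, let $\ell\geq 1$, and set $\boxed{U}:=\{0,\dots,p-1\}^\ell$.

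\begin{definition}
A function $\theta:U\to\R$ is \textit{admissible} if $\theta(0)=0$, it is nondecreasing in each variable, and
\[
\theta(u+v)\leq\theta(u)+\theta(v)\quad\text{whenever } u,\,v,\,u+v\in U.
\]
We denote by $\bar\theta$ its mean value and by $c$ its maximum. For $x\geq0$ we set
\[
m(x):=p^{-\ell}\,\#\{u\in U\mid\theta(u)\leq x\},\qquad
G(x):=\int_0^x m(s)\,ds=p^{-\ell}\sum_{u\in U}(x-\theta(u))_+.
\]
\end{definition}

The maximum is attained at $u^*=(p-1,\dots,p-1)$. Averaging the inequality $\theta(u^*)\leq\theta(u)+\theta(u^*-u)$ gives $c\leq2\bar\theta$. Notice also that $G(x)=x-\bar\theta$ for $x\geq c$.

We recall \textit{Kneser's theorem}: if $S$ and $S'$ are nonempty subsets of a finite abelian group and $\Sigma$ is the stabilizer of $S+S'$, then $|S+S'|\geq|S|+|S'|-|\Sigma|$ (see \cite[Th.~5.5]{TV06}). The monotonicity argument below is of the kind used for Riesz means of eigenvalues in \cite{HS97}.

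\begin{lemma}\label{lem:box}
Let $\theta$ be admissible, with $\bar\theta>0$.
\begin{enumerate}[label=(\alph*)]
\item\label{box-a} If $0\leq s\leq x<c$, then $m(s)+m(x-s)\leq m(x)+1/p$.
\item\label{box-b} The function $(G(x)-x/p)/x^2$ is nondecreasing on $(0,c]$.
\item\label{box-c} For every $x\geq0$ one has $G(x)\leq x^2/(4\bar\theta)+x/p$.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{box-a} We identify $U$ with the group $(\Z/p\Z)^\ell$ and write $S_x=\{\theta\leq x\}$. Take $u\in S_s$ and $v\in S_{x-s}$, and set $w_i=\min\{u_i+v_i,p-1\}$. Since $0\leq w_i-u_i\leq v_i$, we have $\theta(w)\leq\theta(u)+\theta(v)\leq x$. The residue of $u_i+v_i$ modulo $p$ is at most $w_i$. Hence $S_s+S_{x-s}\subset S_x$ in the group. This sumset is nonempty, and it is a proper subset because $x<c$. Its stabilizer has therefore at most $p^{\ell-1}$ elements, and we apply Kneser's theorem.

\ref{box-b} Integrating \ref{box-a} over $s\in[0,x]$ gives $2G(x)\leq x\,m(x)+x/p$. The function in the statement is locally Lipschitz. Almost everywhere, its derivative is
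\[
x^{-3}\big(x\,m(x)+x/p-2G(x)\big)\geq0.
\]

\ref{box-c} If $x\geq c$, then $G(x)=x-\bar\theta\leq x^2/(4\bar\theta)$. If $0<x\leq c$, then by \ref{box-b} we get $G(x)-x/p\leq x^2G(c)/c^2\leq x^2/(4\bar\theta)$.
\end{proof}

The estimate is not asymptotically sharp if $\theta$ grows in two independent directions.

\begin{lemma}\label{lem:strict}
Fix $\ell\geq2$. For infinitely many primes $p$, let $\theta_p$ be an admissible function such that $\theta_p(u)\geq(u_1+u_2)/p$. Assume that $\bar\theta_p\to\kappa/2$. Then the associated functions $G_p$ satisfy
\[
\liminf_{p\to\infty}G_p(\mu)<\frac{\mu^2}{2\kappa},\quad\text{for } 0<\mu<\kappa.
\]
\end{lemma}

\begin{proof}
The maxima $c_p$ are bounded and the functions $m_p$ are monotone with values in $[0,1]$. By Helly's selection theorem we may assume that $c_p\to c$ and that $m_p\to m$ pointwise. Then $G_p$ converges to the primitive $G$ of $m$. We have $G(x)=x-\kappa/2$ for $x\geq c$, and assertions \ref{box-a} and \ref{box-b} of Lemma \ref{lem:box} hold for $m$ and $G$ without the terms in $1/p$.

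Suppose that $G(\mu)\geq\mu^2/(2\kappa)$. Since $x-\kappa/2<x^2/(2\kappa)$ for $x\neq\kappa$, we must have $\mu<c$. Then
\[
\frac1{2\kappa}\leq\frac{G(\mu)}{\mu^2}\leq\frac{G(c)}{c^2}\leq\frac1{2\kappa}.
\]
It follows that $G(x)=x^2/(2\kappa)$ and $m(x)=x/\kappa$ for $\mu<x<c$. Fix such an $x$. As $2G(x)=x\,m(x)$, the inequality $m(s)+m(x-s)\leq m(x)$ is an equality for almost every $s\in[0,x]$. Hence $m(s)=s/\kappa$ for almost every $s\in(0,x-\mu)$. On the other hand, the hypothesis gives $m_p(s)\leq(s+1/p)^2$, so $m(s)\leq s^2$. This is a contradiction for small $s$.
\end{proof}

\section{The Frobenius neighbourhood of a curve}\label{sec:frob}

In this section the ground field is algebraically closed of characteristic $p>0$. We associate an admissible function with a birational map $a:C\to B$. We set $\ell:=b-1$, and we denote by $K$ the function field of $C$ and by $F$ the absolute Frobenius morphisms. We fix the following data:
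\begin{itemize}
\item An effective divisor $\boxed{\Delta}$ on $C$ such that $a_*\cO_C(-\Delta)\subset\cO_{a(C)}$.
\item Vectors $v_1,\dots,v_\ell\in\Lie B$ which, together with the generic tangent vector of $a(C)$, form a basis of $\Lie B\otimes K$.
\end{itemize}
We consider the locally free $\cO_C$-algebra of rank $p^b$
\[
\boxed{\cT}:=a^*F_*\cO_B=\cO_C\otimes_{\cO_B,F}\cO_B.
\]

\begin{lemma}\label{lem:T}
The bundle $\cT$ has degree zero. For every bundle $\cE$ on $C$ one has $h^0(\cE\otimes\cT)\geq p^b\,h^0_a(\cE)$.
\end{lemma}

\begin{proof}
The sheaf $F_*\cO_B$ is the direct image of the structure sheaf by the relative Frobenius $f:B^{(1/p)}\to B$, which is an isogeny of degree $p^b$. By \cite[(3.4)]{M81} it is isomorphic to $\widehat\Phi(\cO_N)$, where $N\subset\widehat B$ is the kernel of the dual isogeny. The scheme $N$ is a fibre of a finite flat morphism of smooth varieties, hence a zero-dimensional local complete intersection. Such a subscheme is a flat limit of reduced subschemes of $\widehat B$. Applying $\widehat\Phi$ to this family, we see that $\cT$ is a flat limit of direct sums of $p^b$ line bundles $a^*\alpha$, with $\alpha\in\Pic^0(B)$. The assertions follow by the constancy of the degree and by semicontinuity.
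\end{proof}

Let $(R,\fm)$ be the local ring of $B$ at the generic point of $a(C)$. It is regular of dimension $\ell$, and its residue field is $K$ since $a$ is birational. The generic stalk of $\cT$ is $R/\fm^{[p]}$, where $\fm^{[p]}$ is generated by the $p$-th powers of the elements of $\fm$. The vectors $v_i$ define a basis of the normal space $(\fm/\fm^2)^\vee$. If $t_1,\dots,t_\ell$ is the dual basis, then
\[
Q:=\gr_\fm(R/\fm^{[p]})=K[t_1,\dots,t_\ell]/(t_1^p,\dots,t_\ell^p)=\bigoplus_{u\in U}K\,t^u.
\]
The $\fm$-adic filtration induces a filtration of $\cT$ by subbundles. Its graded algebra $\gr\cT$ is a subsheaf of the constant sheaf $Q$. A local section $h$ of $\cO_C$ acts on $\gr\cT$ as multiplication by $h^p\in K$.

\begin{definition}
We denote by $\boxed{\cS}\subset Q$ the sheaf spanned by $\gr\cT$ over the subring $\cO_C\subset K$. It is a graded $\cO_C$-algebra, locally free of rank $p^\ell$.
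\end{definition}

\begin{lemma}\label{lem:S}
\begin{enumerate}[label=(\alph*)]
\item\label{S-a} One has $\cS\cap K=\cO_C$ and $F_*(\cS(-\Delta))\subset\gr\cT\subset F_*\cS$.
\item\label{S-b} The derivations $\partial/\partial t_i$ of $Q$ preserve $\cS$.
\item\label{S-c} If $v_i$ belongs to the image of the differential of $a$ at a point $P_i\in C$, then $\partial/\partial t_i$ maps $\cS$ into $\cS(-P_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{S-a} At a point $P\in C$, the part of degree zero of $\gr\cT$ is the subring $\cO_{C,P}^{\,p}\cdot\cO_{a(C),a(P)}$ of $\cO_{C,P}$. This gives the first equality. Any element of $\cO_C(-\Delta)_P$ has the form $h/\sigma$, where $h\in(a_*\cO_C(-\Delta))_{a(P)}$, and $\sigma\in(a_*\cO_C)_{a(P)}$ is a unit at $P$. Since $h/\sigma=\sigma^{-p}(h\sigma^{p-1})$, it belongs to this subring. Therefore
\[
\cS(-\Delta)=\cO_C(-\Delta)\cdot\gr\cT\subset\gr\cT.
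\]
The other inclusion holds by definition.

\ref{S-b} An invariant vector field $v$ is a derivation of $\cO_B$ which kills $p$-th powers, so $1\otimes v$ is a derivation of $\cT$. It maps $\fm^j$ into $\fm^{j-1}$. It thus induces a derivation $\partial_v$ of $Q$ of degree $-1$ which preserves $\gr\cT$. For degree reasons $\partial_v$ is $K$-linear, hence it preserves $\cS$. On $\fm/\fm^2$ it is the pairing with the normal component of $v$. In particular $\partial_{v_i}=\partial/\partial t_i$.

\ref{S-c} We extend $v\mapsto\partial_v$ by $K$-linearity to $\Lie B\otimes K$. Then $\partial_w$ preserves $\cS_{P_i}$ if $w\in\Lie B\otimes\cO_{C,P_i}$, and $\partial_w=0$ if $w$ is tangent to the curve. Let $s$ be a local parameter at $P_i$. By hypothesis, $v_i$ is the sum of a vector field tangent to the curve and of $s\,w$, for some $w\in\Lie B\otimes\cO_{C,P_i}$. Hence $\partial_{v_i}=s\,\partial_w$.
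\end{proof}

We order $U$ lexicographically. For $u\in U$, let $\cS_{\leq u}\subset\cS$ be the subsheaf of the sections which involve only monomials $t^w$ with $w\leq u$. The coefficients of $t^u$ in these sections form a nonzero fractional ideal $\boxed{\Lambda_u}\subset K$. The line bundles $\Lambda_u$ are the graded pieces of a filtration of $\cS$. We set
\[
\boxed{\theta(u)}:=-\frac1p\deg\Lambda_u.
\]

\begin{proposition}\label{prop:theta}
The function $\theta$ is admissible, and
\begin{equation}\label{eq:mean}
(p-1)(g-1)-\deg\Delta\ \leq\ p\,\bar\theta\ \leq\ (p-1)(g-1).
\end{equation}
If $\ell\geq2$ and $v_1,v_2$ satisfy the hypothesis of Lemma \ref{lem:S}\,\ref{S-c}, then $\theta(u)\geq(u_1+u_2)/p$.
\end{proposition}

\begin{proof}
We have $\Lambda_0=\cO_C$. Since $\cS$ is an algebra and the order is compatible with addition, $\Lambda_u\Lambda_v\subset\Lambda_{u+v}$ whenever $u+v\in U$. This proves the subadditivity.

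Denote by $\epsilon_1,\dots,\epsilon_\ell$ the canonical basis of $\Z^\ell$, and assume that $u_i>0$. The derivation $\partial/\partial t_i$ maps $\cS_{\leq u}$ into $\cS_{\leq u-\epsilon_i}$. It multiplies the leading coefficient by $u_i$, which is invertible since $u_i<p$. Thus $\Lambda_u\subset\Lambda_{u-\epsilon_i}$, and $\theta$ is nondecreasing in each variable. In the situation of Lemma \ref{lem:S}\,\ref{S-c} we get $\Lambda_u\subset\Lambda_{u-\epsilon_i}(-P_i)$, which implies the last assertion.

By Lemma \ref{lem:T} one has $\chi(\gr\cT)=p^{\ell+1}(1-g)$, while $\chi(\cS)=p^\ell(1-g-p\,\bar\theta)$. Lemma \ref{lem:S}\,\ref{S-a} shows that $0\leq\chi(\cS)-\chi(\gr\cT)\leq p^\ell\deg\Delta$. This is \eqref{eq:mean}.
\end{proof}

\begin{proposition}\label{prop:count}
Let $\cE$ be a semistable bundle of rank $n$ and slope $\mu\geq0$. If $G$ is the function associated with $\theta$, then
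\[
\frac{h^0_a(\cE)}{n}\leq G(\mu)+\frac{(n-1)\kappa+1}{p}.
\]
\end{proposition}

\begin{proof}
A bundle $\mathcal V$ of rank $n$ satisfies $h^0(\mathcal V)\leq n\,(\mu_{\max}(\mathcal V)+1)_+$. Indeed, it has no sections if $\mu_{\max}(\mathcal V)<0$, and subtracting a point removes at most $n$ sections. By a theorem of Shepherd-Barron and Sun \cite{SB98,S99}, the semistability of $\cE$ implies that $\mu_{\max}(F^*\cE)-\mu_{\min}(F^*\cE)\leq(n-1)\kappa$. Hence $\mu_{\max}(F^*\cE)\leq p\mu+(n-1)\kappa$.

By Lemma \ref{lem:T}, Lemma \ref{lem:S}\,\ref{S-a} and the projection formula we obtain
\begin{align*}
p^{\ell+1}h^0_a(\cE)&\leq h^0(\cE\otimes\gr\cT)\leq h^0(F^*\cE\otimes\cS)\leq\sum_{u\in U}h^0(F^*\cE\otimes\Lambda_u)\\
&\leq n\sum_{u\in U}\big(p\mu+(n-1)\kappa+1-p\,\theta(u)\big)_+ .
\end{align*}
We divide by $np^{\ell+1}$ and use that $G$ is $1$-Lipschitz.
\end{proof}

\section{The continuous rank of a semistable bundle}\label{sec:bound}

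In this section we return to the complex numbers and we prove Theorem \ref{thmB}.

\begin{theorem}\label{thm:bound}
Let $a:C\to B$ be birational, and let $\cE$ be a semistable bundle of rank $n$ and slope $\mu\geq0$. Then
\[
h^0_a(\cE)\leq\frac{n\,\mu^2}{2\kappa}.
\]
The inequality is strict if $a$ is strongly generating, $\dim B\geq3$ and $0<\mu<\kappa$.
\end{theorem}

\begin{proof}
By Remark \ref{rem:strong} we may assume that $a$ is strongly generating, so that the tangent lines of $a(C)$ span $\Lie B$. Choose points $P_1,\dots,P_\ell\in C$, with $\ell=b-1$, and linearly independent vectors $v_1,\dots,v_\ell$ such that $v_i$ is in the image of the differential of $a$ at $P_i$. The hyperplane which they span does not contain the generic tangent line. In other words, the $1$-form $\det(v_1,\dots,v_\ell,da)$ on $C$ is nonzero. Let $\Delta$ be the conductor divisor of $C\to a(C)$.

We spread out $C$, $B$, $a$, $\cE$, $\Delta$, the $P_i$ and the $v_i$ over an integral scheme of finite type over $\Z$. After shrinking it, the following properties hold on every geometric fibre:
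\begin{itemize}
\item the curve is smooth and connected, and $\cE$ is semistable;
\item $a_*\cO_C(-\Delta)$ is contained in the image of $\cO_B$, so that $a$ is birational;
\item the form $\det(v_1,\dots,v_\ell,da)$ is nonzero, and $v_i$ is in the image of $da$ at $P_i$.
\end{itemize}
The inequality $h^0(\cE\otimes a^*\alpha)\geq h^0_a(\cE)$ defines a closed subset of the dual abelian scheme which contains the generic fibre. Hence it holds everywhere, and the continuous rank does not decrease under reduction.

We apply Section \ref{sec:frob} to closed fibres of characteristic $p\to\infty$. By Proposition \ref{prop:theta} we get admissible functions $\theta_p$ such that $\bar\theta_p\to g-1=\kappa/2$. By Proposition \ref{prop:count} and Lemma \ref{lem:box}\,\ref{box-c},
\[
\frac{h^0_a(\cE)}{n}\leq\liminf_{p\to\infty}G_p(\mu)\leq\frac{\mu^2}{2\kappa}.
\]
If $b\geq3$ and $0<\mu<\kappa$, the second inequality is strict by Lemma \ref{lem:strict}.
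\end{proof}

\section{A Brunn--Minkowski inequality on abelian surfaces}\label{sec:BM}

In this section we compare the continuous rank functions of a line bundle and of its residual. We assume that $B$ is a surface and that $a$ is birational and strongly generating. The curve $\boxed{Z}:=a(C)$ generates $B$, so it is an ample divisor. We take $H=\cO_B(Z)$ in Section \ref{sec:basic}, and we set $\boxed{\eta}:=Z^2$. If $L$ is a line bundle on $C$, we denote by $\boxed{\lambda_L}$ the left derivative of $\psi_L/\eta$. By Theorem \ref{thm:BPS} it is nonnegative, nondecreasing and left continuous.

\begin{lemma}\label{lem:omega}
For small $t>0$ one has $\psi_{\omega_C}(-t)=\kappa/2-\eta t+\eta t^2/2$. In particular, $\lambda_{\omega_C}(y)<1$ for every $y<0$.
\end{lemma}

\begin{proof}
On $\Pic^0(C)$, the first direct image of $\omega_C$ twisted by a Poincar\'e bundle is the structure sheaf of the reduced origin. Its formation commutes with base change, and $\widehat B\to\Pic^0(C)$ is a closed immersion. Hence $R^1\Phi(a_*\omega_C)$ has length one. The isogeny $\varphi_H$ has degree $\chi(H)^2$, so Theorem \ref{thm:JP} gives $h^1_{a_*\omega_C}(-t)=\chi(H)t^2=\eta t^2/2$. The formula follows since $\chi(a_*\omega_C\otimes H^{-t})=\kappa/2-\eta t$. It shows that $\lambda_{\omega_C}(-t)=1-t$ for small $t>0$, and $\lambda_{\omega_C}$ is nondecreasing.
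\end{proof}

The next lemma is Castelnuovo's argument, applied on the covers $C_k$ as in \cite{BPS20}.

\begin{lemma}\label{lem:super}
Let $L_1,L_2$ be line bundles on $C$, and let $y_1,y_2\in\R$ be such that $\lambda_{L_i}(y_i)>0$ for $i=1,2$. Then
\[
\lambda_{L_1\otimes L_2}(y_1+y_2)\geq\min\{1,\ \lambda_{L_1}(y_1)+\lambda_{L_2}(y_2)\}.
\]
\end{lemma}

\begin{proof}
By left continuity we may assume that $y_1$ and $y_2$ are rational. Set $L_3=L_1\otimes L_2$ and $y_3=y_1+y_2$. Take $k$ such that the numbers $k^2y_i$ are integers. For general $\alpha_1,\alpha_2\in\Pic^0(B)$ and $\alpha_3=\alpha_1\otimes\alpha_2$, we consider on $C_k$ the line bundles
\[
N_i=(L_i)_k\otimes a_k^*(H^{k^2y_i}\otimes\alpha_i),\quad i=1,2,3.
\]
Let $\Gamma\subset C_k$ be the pull-back of a general member of the very ample system $|H^3|$. It consists of $3k^2\eta$ points. By \eqref{eq:psi}, the number of conditions which it imposes on $H^0(N_i)$ is
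\[
c_i=k^4\big(\psi_{L_i}(y_i)-\psi_{L_i}(y_i-3/k^2)\big).
\]
Thus $c_1,c_2\geq1$, and $c_i/|\Gamma|$ tends to $\lambda_{L_i}(y_i)$ as $k\to\infty$.

Since $a_k$ is birational, the monodromy group of $\Gamma$ is the full symmetric group (see \cite[Chapter III]{ACGH}). Hence any $c_i$ points of $\Gamma$ impose independent conditions on $H^0(N_i)$. Let $\Gamma'\subset\Gamma$ have at most $c_1+c_2-1$ points, and take $P\in\Gamma'$. We divide $\Gamma'\setminus\{P\}$ into two sets with at most $c_1-1$ and $c_2-1$ points. For $i=1,2$, there is a section of $N_i$ which vanishes on the $i$-th set and not at $P$. The product of these sections separates $P$ from the rest of $\Gamma'$. Therefore $c_3\geq\min\{|\Gamma|,c_1+c_2-1\}$, and we pass to the limit.
\end{proof}

\begin{proposition}\label{prop:BM}
Assume that $L_1\otimes L_2\cong\omega_C$, that $y_1+y_2<0$, and that $\psi_{L_i}(y_i)>0$ for $i=1,2$. Then
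\[
\sqrt{\psi_{L_1}(y_1)}+\sqrt{\psi_{L_2}(y_2)}\leq\sqrt{\psi_{\omega_C}(y_1+y_2)}.
\]
\end{proposition}

\begin{proof}
For a line bundle $L$ and $y\in\R$, the set
\[
\Omega(L,y):=\{(s,t)\in\R^2\mid s<y,\ 0<t<\lambda_L(s)\}
\]
is open and bounded, and its area is $\psi_L(y)/\eta$. By Lemmas \ref{lem:omega} and \ref{lem:super},
\[
\Omega(L_1,y_1)+\Omega(L_2,y_2)\subset\Omega(\omega_C,y_1+y_2).
\]
The two sets on the left are nonempty. We apply the Brunn--Minkowski inequality in the plane.
\end{proof}

\section{Extremal line bundles}\label{sec:equality}

In this section we prove Theorem \ref{thmC}. We assume that $a$ is birational and strongly generating. A line bundle $L$ of degree $d$ is \textit{extremal} if
\[
\boxed{x}:=d/\kappa\in(0,1)\quad\text{and}\quad h^0_a(L)=x^2\kappa/2.
\]
By the Riemann--Roch theorem, $L':=\omega_C\otimes L^{-1}$ is then extremal too, with parameter $\boxed{x'}:=1-x$. By Theorem \ref{thm:bound}, extremal line bundles exist only if $B$ is a surface. We can thus use the notation of Section \ref{sec:BM}.

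The sheaf constructed in the next lemma is related to the destabilizing objects which Lahoz and Rojas \cite{LR} use to compute cohomological rank functions on abelian surfaces. We do not need stability conditions here.

\begin{lemma}\label{lem:G}
If $L$ is extremal, there exist a torsion-free sheaf $\cG$ on $B$ of rank $\rho\geq1$ and a nonzero map $\cG\to a_*L$ such that
\[
\chi(\cG)=x^2\kappa/2,\qquad c_1(\cG)\cdot Z=x\eta,
\]
and, for small $t>0$,
\begin{equation}\label{eq:psiL}
\psi_L(-xt)=x^2\big(\kappa/2-\eta t+\rho\,\eta t^2/2\big).
\end{equation}
\end{lemma}

\begin{proof}
Write $\mathcal R^i=R^i\Phi(a_*L)$. These sheaves vanish for $i\neq0,1$. The sheaf $\mathcal R^0$ is locally the kernel of a map of vector bundles on a smooth surface. Hence it is locally free, of rank $h^0_a(L)>0$. We have a distinguished triangle
\[
\Phi^{-1}(\mathcal R^0)\longrightarrow a_*L\longrightarrow\Phi^{-1}(\mathcal R^1)[-1].
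\]
The functor $\Phi^{-1}$ sends a sheaf to a complex with cohomology in degrees $-2,-1,0$. The cohomology in degree $-2$ is torsion-free, being locally a subsheaf of a vector bundle. The long exact sequence then shows that $\cG:=\Phi^{-1}(\mathcal R^0)$ is a sheaf, and that the nonzero map $\cG\to a_*L$ has torsion-free kernel.

Since $\Phi(\cG)=\mathcal R^0$ is locally free, we have $H^i(\cG\otimes\alpha)=0$ for all $i>0$ and all $\alpha\in\Pic^0(B)$, and $\chi(\cG)=h^0_a(L)$. Denote by $\rho$ the rank of $\cG$. By Theorem \ref{thm:JP}, applied to $a_*L$ and to $\cG$, we get for small $t>0$ that
\begin{equation}\label{eq:expansion}
\psi_L(-t)=\chi(\cG\otimes H^{-t})=x^2\kappa/2-(c_1(\cG)\cdot Z)\,t+\rho\,\eta t^2/2.
\end{equation}

By Theorem \ref{thm:bound} on the curves $C_k$, one has $\psi_L(y)\leq(d+\eta y)^2/(2\kappa)$ for $y$ near $0$. Equality holds at $y=0$. As $\psi_L$ is convex, it is differentiable at $0$ with derivative $d\eta/\kappa=x\eta$. Comparing with \eqref{eq:expansion} we obtain $c_1(\cG)\cdot Z=x\eta$, and then \eqref{eq:psiL}.

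Assume that the torsion subsheaf $\cG_0$ of $\cG$ is nonzero. It injects into $a_*L$, so $c_1(\cG_0)=Z$. A sheaf whose twists by $\Pic^0(B)$ have no higher cohomology is a quotient of a finite sum of line bundles of $\Pic^0(B)$ (see \cite[Prop.~2.13]{PP03}). Hence $c_1(\cG/\cG_0)\cdot Z\geq0$, which gives $x\eta\geq\eta$. This contradiction shows that $\cG$ is torsion-free, and therefore $\rho\geq1$.
\end{proof}

\begin{lemma}\label{lem:rank}
The sheaf $\cG$ of Lemma \ref{lem:G} has rank one.
\end{lemma}

\begin{proof}
Let $\rho'\geq1$ be the rank of the sheaf associated with $L'$. If $\rho\geq2$, then Lemma \ref{lem:omega} and \eqref{eq:psiL} give, for small $t>0$,
\[
\psi_L(-xt)>x^2\,\psi_{\omega_C}(-t)\quad\text{and}\quad\psi_{L'}(-x't)\geq x'^2\,\psi_{\omega_C}(-t).
\]
Since $x+x'=1$, this contradicts Proposition \ref{prop:BM}.
\end{proof}

It remains to analyse the singularities of $Z$. Denote by $\boxed{\delta}$ the length of $a_*\cO_C/\cO_Z$, and by $\Delta$ the conductor divisor on $C$. By adjunction,
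\begin{equation}\label{eq:adj}
\eta=\kappa+2\delta.
\end{equation}
Let $E$ be a divisor on $C$, not necessarily effective. We denote by $\boxed{I_E}\subset\cO_B$ the ideal of the functions whose pull-back is a section of $\cO_C(-E)$, and by $\boxed{z(E)}$ its colength. The ideal $I_\Delta$ is the \textit{adjoint ideal} of $Z$. Since $Z$ is Gorenstein, $z(\Delta)=\delta$.

\begin{lemma}\label{lem:adjoint}
Let $E$ and $E'$ be divisors on $C$ such that $E+E'=\Delta$.
\begin{enumerate}[label=(\alph*)]
\item\label{adj-a} One has $\deg E=\delta+z(E)-z(E')$.
\item\label{adj-b} If $\delta>0$, then either $\delta\leq z(E)+z(E')$ or $\sqrt\delta<\sqrt{z(E)}+\sqrt{z(E')}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{adj-a} We view $\fa=a_*\cO_C(-E)$ and $\fa'=a_*\cO_C(-E')$ as fractional ideals of $\cO_Z$. Then
\[
\deg E-\delta=\chi(\cO_Z)-\chi(\fa)=z(E)-\operatorname{length}\big((\cO_Z+\fa)/\cO_Z\big).
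\]
We have $(\cO_Z:\fa)=\fa'$, so the dual of $\cO_Z+\fa$ is $\cO_Z\cap\fa'$. By Gorenstein duality the last length is equal to $z(E')$.

\ref{adj-b} The ideals $I_E$ and $I_{E'}$ are integrally closed, because they are defined by lower bounds on the orders of vanishing along branches. We use two facts on integrally closed ideals of finite colength on a smooth surface (see \cite[Chapter 14]{HS06}). By the Hoskin--Deligne formula, the colength of such an ideal is $\sum_P\binom{m_P+1}{2}$, where $m_P$ is the order of its weak transform at the proper or infinitely near point $P$. By Zariski's theorem, a product of such ideals is integrally closed, and the orders $m_P$ are additive.

Denote by $m_P$ and $m'_P$ these orders for $I_E$ and $I_{E'}$. Since $I_EI_{E'}\subset I_\Delta$, we get
\[
\delta\leq\sum_P\binom{m_P+m'_P+1}{2}=z(E)+z(E')+\sum_Pm_Pm'_P.
\]
If the last sum vanishes, the first alternative holds. Otherwise, $0<\sum m_P^2<2z(E)$ and $0<\sum m_P'^2<2z(E')$. The Cauchy--Schwarz inequality gives $\sum m_Pm'_P<2\sqrt{z(E)z(E')}$, which implies the second alternative.
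\end{proof}

\begin{theorem}\label{thm:equality}
Let $a:C\to B$ be birational and strongly generating, and let $L$ be a line bundle of degree $x\kappa$, with $0<x<1$. The following conditions are equivalent:
\begin{enumerate}[label=(\alph*)]
\item\label{eq-a} $L$ is extremal.
\item\label{eq-b} $B$ is a surface, $a$ is an embedding, and $L\cong a^*M$ for a line bundle $M$ numerically equivalent to $x\,a(C)$.
\end{enumerate}
In this case $h^0_a(L)=M^2/2$.
\end{theorem}

\begin{proof}
\ref{eq-b} $\Rightarrow$ \ref{eq-a}. Both $M$ and $M^{-1}(Z)$ are ample. Hence $H^0(B,M\otimes\alpha)\to H^0(C,L\otimes a^*\alpha)$ is an isomorphism for every $\alpha\in\Pic^0(B)$. Since $Z^2=\kappa$, we get $h^0_a(L)=M^2/2=x^2\kappa/2$.

\ref{eq-a} $\Rightarrow$ \ref{eq-b}. We know that $B$ is a surface. By Lemmas \ref{lem:G} and \ref{lem:rank} we can write $\cG=M\otimes J$, where $M$ is a line bundle with $M\cdot Z=x\eta$, and $J$ is an ideal of finite colength $w$. The Hodge index theorem gives $M^2\leq x^2\eta$, with equality only if $M$ is numerically equivalent to $xZ$. By \eqref{eq:adj},
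\begin{equation}\label{eq:w}
w=M^2/2-\chi(\cG)\leq x^2(\eta-\kappa)/2=x^2\delta.
\end{equation}

The map $M\otimes J\to a_*L$ identifies $L$ with $a^*M(-E)$, for a divisor $E$ such that $J\cO_C\subset\cO_C(-E)$. Its degree is $x\eta-x\kappa=2x\delta$. Since $J\subset I_E$, we have $z(E)\leq x^2\delta$. Set $E'=\Delta-E$. By Lemma \ref{lem:adjoint}\,\ref{adj-a},
\[
z(E')=\delta+z(E)-2x\delta\leq x'^2\delta.
\]
If $\delta>0$, these two bounds imply that $z(E)+z(E')<\delta$ and $\sqrt{z(E)}+\sqrt{z(E')}\leq\sqrt\delta$. This contradicts Lemma \ref{lem:adjoint}\,\ref{adj-b}.

Hence $\delta=0$, that is, $a$ is an embedding. Now \eqref{eq:w} shows that $J=\cO_B$ and that $M^2=x^2\eta$, so $M$ is numerically equivalent to $xZ$. Finally, the divisor $-E$ is effective of degree zero, so $L\cong a^*M$.
\end{proof}

\section{Abelian varieties in Brill--Noether loci}\label{sec:BN}

In this section we apply the previous results to the inclusion \eqref{eq:translate}. As in the introduction, $B$ is the dual of $A$, the map $a:C\to B$ is dual to $A\subset\Pic^0(C)$, and $Y$ is the normalization of $a(C)$. The map $a$ is strongly generating, and \eqref{eq:translate} means that $h^0_a(L)\geq r+1$. We factor $a=a_Y\circ\pi$, where $\pi:C\to Y$ has degree $e$ and $a_Y$ is birational. Notice that $A\subset\pi^*\Pic^0(Y)$, so $g_Y\geq\dim A\geq1$.

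\begin{theorem}\label{thm:BN}
Assume that $L+A\subset W^r_d(C)$, with $\dim A\geq1$.
\begin{enumerate}[label=(\alph*)]
\item\label{BN-a} One has $e\,(g_Y-1)\leq d^2/(4r+4)$.
\item\label{BN-b} If $A$ does not come from a covering, then $g-1\leq d^2/(4r+4)$.
\item\label{BN-c} If $A$ does not come from a covering, $d<2g-2$ and $g-1=d^2/(4r+4)$, then $B$ is a surface, $a$ is an embedding and $L\cong a^*M$, where $M$ is ample, numerically proportional to $a(C)$, and $M^2=2r+2$.
\end{enumerate}
\end{theorem}

\begin{proof}
\ref{BN-a} We may assume that $g_Y\geq2$. If $\mathcal V\subset\pi_*L$ is a nonzero semistable subsheaf, then $\pi^*\mathcal V$ is semistable and has a nonzero map to $L$. Hence $\mu_{\max}(\pi_*L)\leq d/e$. Let $n_i$ and $\mu_i$ be the ranks and the slopes of the Harder--Narasimhan factors of $\pi_*L$. The factors of negative slope have continuous rank zero. Applying Theorem \ref{thm:bound} on $Y$ to the other factors, we get
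\[
r+1\leq h^0_a(L)=h^0_{a_Y}(\pi_*L)\leq\sum_{\mu_i\geq0}\frac{n_i\,\mu_i^2}{4(g_Y-1)}\leq\frac{d^2}{4e\,(g_Y-1)}.
\]

\ref{BN-b} The hypothesis implies that $e=1$, so $Y=C$.

\ref{BN-c} The map $a$ is birational, and $d>0$ since $\dim A\geq1$. By Theorem \ref{thm:bound},
\[
r+1\leq h^0_a(L)\leq \frac{d^2}{4(g-1)}=r+1.
\]
Thus $L$ is extremal, and we apply Theorem \ref{thm:equality}.
\end{proof}

\begin{remark}
The birationality of $a$ cannot be omitted in Theorem \ref{thm:bound}. If $a$ is a double cover of an elliptic curve and $L$ is the pull-back of a line bundle of degree $r+1$, then $d=2r+2$ and $h^0_a(L)\geq r+1$, while $g$ is arbitrarily large.
\end{remark}

\begin{example}\label{ex:sharp}
Take $r\geq0$ and $k\geq2$. Let $M$ be an ample line bundle of type $(1,r+1)$ on an abelian surface $B$, and let $C$ be a general member of the base point free system $|M^k|$. Then $L=M|_C$ has degree $d=2k(r+1)$, and
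\[
g-1=k^2(r+1)=\frac{d^2}{4(r+1)}.
\]
The group $A=\Pic^0(B)$ embeds in $\Pic^0(C)$ by the Lefschetz theorem, and $L+A\subset W^r_d(C)$ by Theorem \ref{thm:equality}.

Let us check that $A$ does not come from a covering. If $A\subset\pi^*\Pic^0(Y)$ with $\deg\pi\geq2$, then by duality the composition of $C\subset B$ with some isogeny factors through $\pi$. Hence $C$ meets one of its translates by a nonzero point $\tau$ in infinitely many points, so $C+\tau=C$. Such a point $\tau$ belongs to the finite group of translations which preserve $M^k$. This group acts faithfully on $|M^k|$, so a general member has trivial stabilizer. This is a contradiction. Therefore the bound of Theorem \ref{thm:BN}\,\ref{BN-b} is attained for every $r$.

For $r=0$ and $k=2$, we obtain the curves of genus five in the system $|2\Theta|$ of a principally polarized abelian surface. By Theorem \ref{thm:BN}\,\ref{BN-c}, every curve of genus five whose theta divisor $W^0_4$ contains a translate of an abelian variety of positive dimension not coming from a covering is of this form.
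\end{example}

\end{document}
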